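\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{chapter}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Affine curvature flow and analytic limit shapes\\ in last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider directed last-passage percolation on $\Z^d$, $d\ge2$, with i.i.d.\ nonnegative weights. We first show that rare large weights, spread over many scales, act on the limit shape in a universal way. Whatever the distribution of the other weights, they move the shape by the affine normal flow, up to a small quantified error. We then use the smoothing property of this flow to prove regularity of the limit shape itself, for tails that are nearly as heavy as finiteness allows. If
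\[
\Pb(X>s)\asymp s^{-d}(\log s)^{-(d+1)/2}(\log\log s)^{-\beta},\qquad \tfrac{d+1}2<\beta\le d+1,
\]
then the limiting time constant is real analytic and has nonvanishing curvature in every interior direction. Only the order of the tail is prescribed, so such distributions are dense. To our knowledge these are the first nondegenerate i.i.d.\ lattice models, other than the exactly solvable planar ones, whose limit shapes are proved to be analytic or infinitely differentiable.
\end{abstract}

\chapter{Introduction}

This paper is about the limit shape of last-passage percolation in directions away from the boundary of the orthant. We derive a universal equation for the way the shape changes when large weights are added to the model. From it we obtain, in every dimension, a class of weight distributions whose limit shapes are real analytic.

The planar model is best known from queues in series. If customer $i$ needs $X(i,j)$ units of service at station $j$, then the time at which a given customer leaves a given station is the largest sum of service times along a nondecreasing lattice path \cite{GW}. The same maximum makes sense on $\Z^d$. Write $T(0,z)$ for its value over paths from $0$ to $z$. For i.i.d.\ weights with distribution $F$, the limit shape is described by the limiting time constant
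\[
\Psi_F(x)=\lim_{N\to\infty}N^{-1}\E\,T(0,\lfloor Nx\rfloor).
\]

For $d=2$ and exponential weights, Rost \cite{Rost} found $\Psi(x,y)=(\sqrt x+\sqrt y)^2$, and there is a similar formula for geometric weights. For general weights Martin \cite{Martin} proved that $\Psi(1,\alpha)=\mu+2\sigma\sqrt\alpha+o(\sqrt\alpha)$, where $\mu$ and $\sigma^2$ are the mean and variance. Lin \cite{Lin} and Lin and Sepp\"al\"ainen \cite{LS} studied this law when the rows have random distributions. They pointed out that one would like statements about the shape that hold across a class of distributions, and that such statements were available only near the boundary.

In the interior, the basic question is how regular $\Psi_F$ is. Differentiability in the plane was proved only recently, by Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS}, who built on a first-passage argument from \cite{OAI}. Our aim is regularity of all orders, in all dimensions.

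The relevant scale is provided by Baslingker, Spivak and Vir\'ag \cite{BSV}. They proved that $\Psi_F$ is finite exactly when the numbers
\[
\sigma_j=\bigl(2^{jd}\,\Pb(2^j<X\le2^{j+1})\bigr)^{2/(d+1)}
\]
have a finite sum. We show that this sum measures the \emph{time} for which a parabolic equation runs. Restrict $\Psi_F$ to the unit simplex, and let $S_t$ be the solution operator of
\begin{equation}\label{flow}
\partial_tu=\det(-D^2u)^{-1/(d+1)}.
\end{equation}
This is the affine normal flow, written for the support function of a convex set. Let $F_k$ be $F$ conditioned on $[0,2^k]$, and put $R_k=\sum_{j\ge k}\sigma_j$. Theorem \ref{thm:flow} says that if $\Psi_F$ is finite and $\sigma_j=O(1/j)$, then uniformly over all directions
\begin{equation}\label{intro-flow}
\Psi_F=S_\tau\Psi_{F_k}+O(k^{-c}),
\end{equation}
where $\tau$ is of order $R_k$ up to the same error. Thus the whole tail of $F$ acts through the single number $\tau$. Rost's shape is a linear function plus a self-similar solution of \eqref{flow}.

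Equation \eqref{intro-flow} holds for every large $k$. When $R_k$ decays slowly, the error is far smaller than the scale on which the flow smooths. Theorem \ref{thm:reg} concludes that $\Psi_F$ is real analytic, with nonvanishing curvature, as soon as $R_k\ge c/\log k$. This covers every distribution on $[0,\infty)$ with
\begin{equation}\label{example}
\Pb(X>s)\asymp s^{-d}(\log s)^{-(d+1)/2}(\log\log s)^{-\beta}\qquad(s\to\infty)
\end{equation}
and $\frac{d+1}2<\beta\le d+1$. For $\beta>d+1$ we get $C^\infty$. For tails of order $s^{-d}(\log s)^{-\beta}$ we get any prescribed number of derivatives once $\beta>\frac{d+1}2$ is close enough to $\frac{d+1}2$. The bulk of the distribution is arbitrary, and atoms are allowed. The heavy tail is essential to the method, and we do not settle smoothness for light-tailed weights.

Here is why \eqref{flow} appears. Between two very large weights, the smaller weights obey their law of large numbers and are felt only through their shape function $u$. A path that changes its slope by a small vector $w$ in order to collect large weights pays $\frac12w\cdot(-D^2u)w$ per unit length. The large weights form nearly a Poisson process. A linear change of variables turns the cost into $\frac12|w|^2$ and only rescales the intensity. As a result, the net gain is a constant multiple of $\det(-D^2u)^{-1/(d+1)}$.

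The proof has to overcome three difficulties. The scales in $F$ are not separated, so we create gaps and average over their positions. The cost is quadratic only for small slopes, so we show that steep segments can be removed cheaply. Finally, smoothing for a short time gives analyticity only with a small radius, so we show that a fixed radius passes from each approximation to the next.

\medskip
{\sl Further remarks on the literature.}
Ganguly, Ginsburg and Nam \cite{GGN} showed that many scales contribute when the tail exponent is $d$. The Poisson model with quadratic cost goes back to Bakhtin, Cator and Khanin \cite{BCK}; see also \cite{BT}. It is the main tool of \cite{BSV}, which is the work closest to ours. That paper determines $\Psi_F(1,\dots,1)$ up to constant factors, and we use its bounds.

The affine normal flow was studied by Andrews \cite{Andrews} for compact convex sets and by Loftin and Tsui \cite{LT1,LT2} for noncompact ones. Calder and Smart \cite{CS} obtained it as the limit of random convex hull peeling, also by way of a Poisson problem for paraboloids. Passing from a monotone one-step estimate to a PDE follows the scheme of Barles and Souganidis \cite{BS}.

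Recent preprints report convergence to the directed landscape for particular nonsolvable planar models; see the account in \cite{KPZEW}. We do not use these results.

\medskip
{\sl Organization of the paper.}
Chapter \ref{ch:def} defines the model and the flow, and proves derivative bounds for the flow. Chapter \ref{ch:aux} treats two auxiliary models, one with bounded weights and one with Poisson weights. Chapter \ref{ch:main} contains the main theorems: the evolution law in Section \ref{sec:flow} and analyticity in Section \ref{sec:reg}.

\medskip
{\sl Some frequently used notation.}
Throughout, $n=d-1$ and $\one=(1,\dots,1)$. We write $\Delta=\{x\in(0,\infty)^d:|x|_1=1\}$ and $\Delta_\delta=\{x\in\Delta:\min_ix_i\ge\delta\}$, and use $v=(x_1,\dots,x_n)$ as the coordinate on $\Delta$. A $1$-homogeneous function $g$ is identified with its restriction to $\Delta$. Then $D^2g$ is its Hessian in $v$, and $\|g\|=\sup_\Delta|g|$. For negative definite $M$ we put $f(M)=\det(-M)^{-1/(d+1)}$. Unless stated otherwise, the positive constants $c,C$ depend only on $d$ and may change from line to line.

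\chapter{The limiting time constant and the affine normal flow}\label{ch:def}

\section{The last-passage percolation model}

Let $\{X(z):z\in\Z^d\}$ be i.i.d.\ with distribution $F$ on $[0,\infty)$. For $z\le z'$, let $T(z,z')$ be the largest total weight of a nondecreasing nearest-neighbor path from $z$ to $z'$. The site $z$ is counted and $z'$ is not.

Let $\cG$ be the class of nonnegative, concave, $1$-homogeneous functions on $(0,\infty)^d$. Each $g\in\cG$ is nondecreasing, satisfies $\|g\|\le g(\one)$, and extends continuously to the closed orthant. We always use this extension.

By the usual superadditivity argument (see \cite{Martin,Lin}), $\Psi_F$ is either identically infinite or in $\cG$. For $z$ with positive integer coordinates, $\Psi_F(z)=\sup_NN^{-1}\E T(0,Nz)$. Hence $\E T(0,z)\le\Psi_F(z)$ for all $z\in\Z_+^d$. As a function of the weights, $\Psi$ is monotone, sublinear, and continuous along increasing sequences. For bounded weights, $N^{-1}T(0,z_N)\to\Psi_F(x)$ in probability whenever $z_N/N\to x\in(0,\infty)^d$.

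We call $(2^j,2^{j+1}]$ the $j$th \emph{octave}. For a measure $\nu$ on $[0,\infty)$ put
\[
\sigma_j(\nu)=\bigl(2^{jd}\nu(2^j,2^{j+1}]\bigr)^{2/(d+1)},\qquad R_k(\nu)=\sum_{j\ge k}\sigma_j(\nu).
\]
Since $s\mapsto s^{2/(d+1)}$ is subadditive,
\begin{equation}\label{Rtail}
R_k(\nu)\asymp\sum_{j\ge k}\bigl(2^{jd}\nu(2^j,\infty)\bigr)^{2/(d+1)}.
\end{equation}
We quote from \cite[Theorem 4]{BSV}, with the tail integral there written as a sum over octaves, the bound
\begin{equation}\label{BSV1}
\Psi_F(\one)\asymp\Bigl(\sum_{j\in\Z}\sigma_j(F)\Bigr)^{(d+1)/(2d)}.
\end{equation}
It holds for every $F$, with constants that depend only on $d$.

\section{The flow and its properties}

We recall the flow from \cite{LT1,LT2}. Let $\cK\subset\R^d$ be an unbounded closed convex set with nonempty interior that contains no line. Exhausting $\cK$ by smooth compact convex bodies and taking the limit of their affine normal flows gives a decreasing family $\cK(t)$, $t\ge0$, of sets of the same kind. This flow is a semigroup and preserves inclusion. For an affine map $\Phi$ with determinant $\lambda>0$,
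\begin{equation}\label{cov}
\Phi(\cK(t))=(\Phi\cK)(\lambda^{2/(d+1)}t).
\end{equation}
The orthant evolves into Calabi's affine sphere:
\begin{equation}\label{calabi}
\R_+^d(t)=\{p\in\R_+^d:\ p_1\cdots p_d\ge c_d\,t^{(d+1)/2}\}.
\end{equation}

For $g\in\cG$ let $\cK_g=\{p:\ p\cdot x\ge g(x)\text{ for all }x\in\Delta\}$, a subset of $\R^d_+$. Define
\[
S_tg(x)=\inf\{p\cdot x:\ p\in\cK_g(t)\}.
\]
The regularity theorem of \cite{LT1,LT2} says that $u(t,\cdot)=S_tg$ is smooth on $(0,\infty)\times\Delta$, has negative definite Hessian, and solves $u_t=f(D^2u)$.

By \eqref{calabi}, $S_t0(x)=c_d't^{(d+1)/(2d)}(x_1\cdots x_d)^{1/d}$. If $p$ is a supergradient of $g$ at $x$, then $p+\R_+^d\subset\cK_g$. Adding a constant to $g$ on $\Delta$ translates $\cK_g$. Preservation of inclusion therefore gives
\begin{equation}\label{basic}
g\le S_tg\le g+S_t0,\qquad \|S_tg-S_tg'\|\le\|g-g'\|.
\end{equation}

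We need the smoothing with polynomial constants. As in \cite{LT1}, the ingredients are Calabi's barrier and a Pogorelov estimate of the type in \cite{GH}.

\begin{prop}\label{pr:smooth}
For each $m\ge2$ there is $C_m=C_m(d)$ with the following property. If $0<\delta\le\frac12$, $g\in\cG$ and $\|g\|\le1/\delta$, then on $[\delta,1/\delta]\times\Delta_\delta$ the function $u=S_tg$ satisfies $-D^2u\ge\delta^{C_m}I$, and its derivatives in $(t,v)$ of order at most $m$ are bounded by $\delta^{-C_m}$.
\end{prop}

\begin{proof}
Call a positive quantity \emph{polynomial} if it lies between $\delta^C$ and $\delta^{-C}$. Each step below may also be applied with $\delta$ replaced by a power of $\delta$. Write $\cK=\cK_g$ and $H=u-g$, and fix $(t_0,v_0)\in[\delta,1/\delta]\times\Delta_\delta$.

\textbf{Step 1:} the speed. Let $x\in\Delta$, with largest coordinate $x_d$, say. The set $\cK$ lies in the cone where $p_1,\dots,p_{d-1}$ and $(p\cdot x-g(x))/x_d$ are nonnegative. This cone is a volume-preserving affine image of the orthant. By \eqref{calabi},
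\begin{equation}\label{depth}
p\cdot x-g(x)\ge c\,t^{(d+1)/2}|p|^{1-d}\qquad\text{for }p\in\cK(t),\ x\in\Delta.
\end{equation}
The gradient $p\in\R^d$ of $S_tg$ at $x$ belongs to $\cK(t)$ and satisfies $0\le p_i\le u(t,x)/x_i$. The analogous bound holds for supergradients of $g$. So near $(t_0,v_0)$ the function $H$ is polynomial and has a polynomial Lipschitz bound in $v$.

Now let $\lambda\ge1$. The map $p\mapsto p+(\lambda-1)(p\cdot x-g(x))\one$ has determinant $\lambda$ and sends $\cK$ into itself. By \eqref{cov}, $H(\lambda^{2/(d+1)}t,x)\le\lambda H(t,x)$. Dilation by $\lambda$ about a supergradient of $g$ at $x$ sends $\cK$ onto a larger set, so $H(\lambda^{2d/(d+1)}t,x)\ge\lambda H(t,x)$. Differentiating at $\lambda=1$ gives
\[
\frac{d+1}{2d}\,H\le t\,u_t\le\frac{d+1}2\,H .
\]
Thus $u_t$ is polynomial. Moreover, on a cylinder of polynomial size around $(t_0,v_0)$ it varies by a factor that depends only on $d$.

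\textbf{Step 2:} Pogorelov's estimate. Let $w$ be $u$ minus an affine function of $v$. Suppose that $\Omega=\{w>0,\ t\le t_0\}$ has compact closure in $(0,t_0]\times\Delta$, and put $\Gamma=\sup_\Omega|\nabla w|$. We claim that
\begin{equation}\label{pog}
w\,|D^2w|\le C\Gamma^2\quad\text{on }\Omega.
\end{equation}
Put $\phi=-w$ and $\cL=\sum\phi^{ij}\partial_{ij}-(d+1)u_t^{-1}\partial_t$, where $(\phi^{ij})=(D^2\phi)^{-1}$. Then $\cL w=-2d$. Differentiating $\log\det D^2\phi+(d+1)\log u_t=0$ gives
\[
\cL\phi_1=0,\qquad \cL\phi_{11}\ge\sum\phi^{ik}\phi^{jl}\phi_{1ij}\phi_{1kl}.
\]
Consider a point where $\log w+\log\phi_{11}+\phi_1^2/(2\Gamma^2)$ is maximal. After a volume-preserving linear change of variables that keeps $\partial_1$, we may assume that $D^2\phi$ is diagonal there. Then $w_i/w=-\phi_{11i}/\phi_{11}$ for $i\ge2$. Applying $\cL$ at this point,
\[
0\ge-\frac{2d}w-\sum_i\frac{w_i^2}{w^2\phi_{ii}}+\sum_{i\ge2}\frac{\phi_{11i}^2}{\phi_{11}^2\phi_{ii}}+\frac{\phi_{11}}{\Gamma^2}
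\ge-\frac{2d}w-\frac{\Gamma^2}{w^2\phi_{11}}+\frac{\phi_{11}}{\Gamma^2}.
\]
Hence $w\phi_{11}\le(2d+1)\Gamma^2$ there. The first coordinate direction was arbitrary, so \eqref{pog} follows.

\textbf{Step 3:} the Hessian. Let $p$ be the gradient of $S_{t_0}g$ at $v_0$. By \eqref{depth} there is a polynomial $\eta$ such that $p\cdot x-g(x)\ge3\eta$ on $\Delta$. Take $w=u-p\cdot x+\eta$. Then $w(t_0,v_0)=\eta$ and $w\le H-2\eta\le S_t0-2\eta$. On $\Omega$, therefore, $t$ and all $x_i$ have polynomial lower bounds, and $\Gamma$ has a polynomial upper bound. Now \eqref{pog} bounds $|D^2u(t_0,v_0)|$ polynomially. Since $\det(-D^2u)=u_t^{-(d+1)}$, all eigenvalues of $-D^2u$ are polynomial.

\textbf{Step 4:} higher derivatives. Subtract from $u$ the tangent plane of $u(t_0,\cdot)$ at $v_0$, and let $\Sigma=\{u(t_0,\cdot)>-\eta'\}$. Take $\eta'$ polynomial and so small that $[t_0-\sqrt{\eta'},t_0]\times\Sigma$ lies in the cylinder of Step 1. By John's lemma, an affine map takes $\Sigma$ to a set $\tilde\Sigma$ between concentric balls of radii $1$ and $n$. Let $\tilde u$ be $u/\eta'$ in the new variable, with time shifted so that $t_0$ becomes $0$ and rescaled so that the equation is unchanged. By Step 3 these changes of variables, and their inverses, have polynomial norms.

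The speed $\tilde u_t=f(D^2\tilde u)$ varies by a bounded factor. The function $\tilde u(0,\cdot)+1$ vanishes on $\partial\tilde\Sigma$ and has maximum $1$. Comparison with paraboloids gives $\det(-D^2\tilde u)\asymp1$, and so $\tilde u_t\asymp1$. The rescaled time interval has length of order $u_t/\sqrt{\eta'}$, which we may take to be large.

Put $w=\tilde u+\frac12$. The set $\Omega$ lies in $[-C,0]\times\{\tilde u(0,\cdot)>-\frac12\}$. By Aleksandrov's maximum principle \cite[Section 1.4]{Gut}, the second factor is at distance at least $c$ from $\partial\tilde\Sigma$. Since $\tilde u$ is concave in space and bounded on $[-C,0]\times\tilde\Sigma$, we have $\Gamma\le C$. Hence $w\ge\frac14$ on a backward cylinder of size $c$ at the image of $(t_0,v_0)$. There \eqref{pog} gives $cI\le-D^2\tilde u\le CI$.

The equation is now uniformly parabolic, and $f$ is convex. The Evans--Krylov and Schauder estimates \cite{Lieb} bound every derivative of $\tilde u$ at this point by a constant that depends only on $d$ and its order. Undoing the changes of variables finishes the proof.
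\end{proof}

\chapter{Results for bounded and Poisson models}\label{ch:aux}

\section{Bounded weights}

The next lemma says that weights bounded by $L$ are essentially deterministic on length scales slightly larger than $L$. Part (b) is a simple form of Alexander's convex hull argument \cite{Alex}.

\begin{lem}\label{lem:bdd}
Let $K$ be large, depending on $d$, and let $1\le L\le2^K$. Consider i.i.d.\ weights in $[0,L]$ whose time constant $g$ satisfies $\|g\|\le K$.

{\rm(a)} With probability tending to $1$ as $N\to\infty$, every sequence $0=z^0\le\dots\le z^{m+1}$ with $|z^{m+1}|_1=N$ and $m\le N/(K^7L)$ satisfies
\[
\sum_iT(z^i,z^{i+1})\le\sum_i\E T(z^i,z^{i+1})+K^{-2}N.
\]

{\rm(b)} For $z$ with positive integer coordinates, $\E T(0,z)\ge g(z)-K^{-2}|z|_1-K^9L$.
\end{lem}

\begin{proof}
(a) Fix the sequence, and call the sum on the left $Z$. Setting one weight to zero lowers $Z$ by at most that weight, and not at all if the site is off a chosen optimal path. So $Z/L$ is self-bounding. By \cite[Theorem 6.12]{BLM},
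\[
\Pb(Z\ge\E Z+s)\le\exp\Bigl(-\frac{s^2}{2L(\E Z+s/3)}\Bigr).
\]
With $\E Z\le KN$ and $s=K^{-2}N$, this is at most $\exp(-N/(3K^5L))$. A sequence is determined by $d(m+1)$ nonnegative integers with sum $N$. For large $N$ there are therefore at most $\exp(CN/(K^6L))$ sequences, and a union bound applies.

(b) Put $\ell=\lceil K^7L\rceil$. Let $e(y)=\E T(0,y)$ for $y\in\Z^d_+$ with $|y|_1=\ell$, and let $\hat e$ be the concave envelope of $e$. Cut an optimal path into pieces of length $\ell$ and apply (a). This gives $g(x)\le\hat e(\ell x)/\ell+K^{-2}$ on $\Delta$.

Let $x=z/|z|_1$. Write $\ell x$ as a convex combination $\sum\alpha_iy_i$ of at most $d+1$ lattice points with $\hat e(\ell x)=\sum\alpha_ie(y_i)$. Concatenating $\lfloor\alpha_i|z|_1/\ell\rfloor$ copies of each $y_i$, we get
\[
\E T(0,z)\ge|z|_1\hat e(\ell x)/\ell-(d+1)K\ell.\qedhere
\]
\end{proof}

\section{The Poisson model with quadratic cost}

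Let $\nu$ be a finite measure with bounded support in $(0,\infty)$. Consider a Poisson process on $\R^n\times\R\times(0,\infty)$ with intensity $dy\,dh\,\nu(dw)$. Its points are \emph{marks}, with position $y$, \emph{height} $h$ and weight $w$. A \emph{chain} is a polygon $\pi:[0,N]\to\R^n$ with $\pi(0)=\pi(N)=0$ whose interior vertices are marks. Let $W(\pi)$ be their total weight, and call $\int|\pi'|$ the \emph{variation} of $\pi$. Set
\[
Q(N)=\sup_\pi\Bigl\{W(\pi)-\frac12\int_0^N|\pi'|^2\Bigr\},\qquad G(\nu)=\lim_{N\to\infty}\frac{\E Q(N)}N.
\]
We have
\begin{equation}\label{G}
G(\lambda\nu)=\lambda^{2/(d+1)}G(\nu),\qquad G(\nu)\asymp\sum_{j\in\Z}\sigma_j(\nu).
\end{equation}
The first relation holds because $(y,h)\mapsto(sy,s^2h)$ preserves the cost and multiplies volume by $s^{d+1}$. The second is again \cite[Theorem 4]{BSV}, with constants that depend only on $d$. By Kingman's theorem, $Q(N)/N\to G(\nu)$ almost surely along the integers.

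A lattice model supplies a quadratic cost only for small slopes. Beyond that, concavity supplies a linear one. So we introduce the convex, $r$-Lipschitz function
\[
\Lambda_r(w)=\begin{cases}|w|^2/2,&|w|\le r,\\ r|w|-r^2/2,&|w|>r.\end{cases}
\]
The next result shows that $G(\nu)$ hardly changes if steep segments are made cheaper, or if they are forbidden.

\begin{prop}\label{pr:prune}
There are $C_1,C_2$, depending only on $d$, with the following property. Let $K,J$ be positive integers and $0<b\le1$. Suppose that $\nu$ is carried by $(2^K,2^{K+J}]$ and that $\nu(2^j,\infty)\le(b2^{-j})^d$ for all integers $j\ge K$. Let
\[
C_1(Jb)^{d/(d+1)}\le V\le r\le1,\qquad \e=C_2(V/r)^{1/(2d)}V^2.
\]
Then with probability tending to $1$ as $N\to\infty$:

{\rm(a)} every chain satisfies $W(\pi)-\int\Lambda_r(\pi')\le(G(\nu)+\e)N$;

{\rm(b)} there is a chain with $W(\pi)-\frac12\int|\pi'|^2\ge(G(\nu)-\e)N$ in which every segment has slope at most $r$ and height increment at least $V2^K$.
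\end{prop}

\begin{proof}
\textbf{Step 1:} counting. Take a Poisson process on $\R^n\times\R$ with intensity at most $\lambda$, and let $U>0$. Consider sequences of $m$ of its points with increasing heights in $(0,N)$ and $\sum|y_i-y_{i-1}|\le UN$, where $y_0=0$. Their expected number is at most
\[
\lambda^m\,\frac{N^m}{m!}\,\frac{C^m(UN)^{nm}}{(nm)!}\le\Bigl(\frac{C\lambda U^nN^d}{m^d}\Bigr)^m .
\]
So, except with probability $\exp(-(\lambda U^n)^{1/d}N)$, a polygon from the origin with variation at most $UN$ meets at most
\begin{equation}\label{count}
C(\lambda U^n)^{1/d}N
\end{equation}
points. By the Mecke formula, the same bound with $\lambda^2|E|$ in place of $\lambda$ applies to the number of disjoint pairs of points on the polygon whose difference lies in a given set $E$.

Put $\lambda_j=(b2^{-j})^d$. Apply \eqref{count} to each octave and to $U=2^iV$ for all $i\ge0$. With probability tending to $1$, every chain with variation $UN>VN$ has $W(\pi)\le CJb\,U^{n/d}N$. By Jensen's inequality its cost $\int\Lambda_r(\pi')$ is at least $VUN/2$, which exceeds its weight if $C_1$ is large. Hence
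\begin{equation}\label{var}
W(\pi)\ge\int\Lambda_r(\pi')\quad\text{implies}\quad\int|\pi'|\le VN.
\end{equation}

\textbf{Step 2:} pruning. Let $\pi$ have variation at most $VN$. Rank its vertices by weight, breaking ties arbitrarily and ranking the two endpoints highest. Say that two vertices \emph{conflict} if their difference $(y,h)$ has $|y|>r|h|$ or $|h|<V2^K$. Delete every mark that conflicts with a higher-ranked vertex. For large $N$ the remaining chain $\tilde\pi$ has no conflicts. We bound the deleted weight.

Put $\rho=V/r$ and $q=\rho^{-1/(2d)}$. Let $\mathcal U$ be the union of the intervals $I$ between heights of vertices for which $\int_I|\pi'|>r|I|$. A minimal subcover has overlap at most two, so $|\mathcal U|\le2\rho N$. Let $\pi_j$ be the chain through those marks of $\pi$ that are heavier than $2^j$. Call a segment of $\pi_j$ \emph{bad} if its height interval is shorter than $V2^K$ or is contained in $\mathcal U$. A deleted mark in octave $j$ is an endpoint of a bad segment of $\pi_j$, namely the one that leads toward the vertex responsible for the deletion.

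Let $\ell=(\lambda_jV^n)^{-1/d}$. Then $\ell\ge2^K$, and so $q\rho\ell\ge V2^K$. There are three kinds of bad segments, according to the increment $(y,h)$.
\begin{enumerate}
\item At most $N/(q\ell)$ segments have $|y|>qV\ell$, by the bound on the variation.
\item Bad segments with $h>q\rho\ell$ lie over $\mathcal U$, so there are at most $2N/(q\ell)$ of them.
\item The others have increments in a set $E$ with $|E|\le Cq^d\rho/\lambda_j=Cq^{-d}/\lambda_j$. Omit the two end segments of $\pi_j$ and take every second one of the rest. This gives disjoint pairs of marks. By Step 1 there are at most $CN/(q\ell)$ such segments, with probability tending to $1$, simultaneously for all $\pi$.
\end{enumerate}
Since $2^j/\ell=bV^{n/d}$, the deleted weight is at most $CJbV^{n/d}N/q$. This is at most $\e N/2$ if $C_2$ is large.

\textbf{Step 3:} conclusion. Deleting vertices does not increase a convex cost. By \eqref{var}, every chain with $W(\pi)\ge\int\Lambda_r(\pi')$ therefore satisfies
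\[
W(\pi)-\int\Lambda_r(\pi')-\frac{\e N}2\le W(\tilde\pi)-\frac12\int|\tilde\pi'|^2\le Q(N).
\]
This gives (a). For (b), apply the first inequality to a chain whose quadratic value is at least $\max\{0,Q(N)-1\}$, and use $\Lambda_r(w)\le|w|^2/2$.
\end{proof}

\chapter{Universality and regularity results}\label{ch:main}

\section{Evolution of the limiting shape}\label{sec:flow}

Recall that $F_k$ is $F$ conditioned on $[0,2^k]$. Our first main theorem describes the effect of restoring the tail.

\begin{thm}\label{thm:flow}
There are $c,C>0$, depending only on $d$, such that the following holds for every $A\ge1$ and every integer $k\ge k_0(d,A)$. Let $F$ be a distribution on $[0,\infty)$ with
\[
\Psi_F(\one)\le A\qquad\text{and}\qquad\sigma_j(F)\le A/j\quad\text{for all }j\ge k.
\]
Then there is $\tau\ge0$ such that
\[
\|\Psi_F-S_\tau\Psi_{F_k}\|\le k^{-c}\qquad\text{and}\qquad C^{-1}R_k(F)-k^{-c}\le\tau\le CR_k(F).
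\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:flow}}

By \emph{adding marks with intensity $\nu$} to i.i.d.\ weights $Y$ we mean the following. Take an independent Poisson process on $\R^d\times(0,\infty)$ with intensity $dx\,\nu(dw)$. Replace $Y(z)$ by the maximum of $Y(z)$ and the weights of the marks in the cell $z+[0,1)^d$.

Fix a small $a=a(d)>0$. Call a concave function $\phi$ on $\Delta$ \emph{$K$-regular} at $v_0$ if
\[
K^{-a}I\le-D^2\phi\le K^aI\quad\text{and}\quad|D^3\phi|\le K^a\qquad\text{on }\Delta\cap B(v_0,K^{-a}).
\]
The first lemma shows that a block of octaves, separated from the lower weights by a gap, makes one time step of the flow.

\begin{lem}\label{lem:step}
Let $K$ be a large integer. Let $Y$ be i.i.d.\ weights in $[0,L]$, where $L=2^{K-K^a/2}$, whose time constant $g$ satisfies $\|g\|\le K$. Let $\nu$ be carried by $(2^K,2^{K+K^{3a}}]$, with
\[
\nu(2^j,\infty)\le2^{-jd}K^{a-(d+1)/2}\qquad\text{for all integers }j\ge K.
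\]
Let $g'$ be the time constant after adding marks with intensity $\nu$. Suppose that $\phi$ is $K$-regular at $v_0$, and put $\gamma=G(\nu)f(D^2\phi(v_0))$.

{\rm(a)} If $g\le\phi$ on $\Delta$, then $g'(v_0)\le\phi(v_0)+\gamma+K^{-1-1/(10d)}$.

{\rm(b)} If $g\ge\phi$ on $\Delta$ and $B(v_0,K^{-a})\subset\Delta$, then $g'(v_0)\ge\phi(v_0)+\gamma-K^{-1-1/(10d)}$.
\end{lem}

\begin{proof}
Put $r=K^{-1/4}$ and $M_\pm=-(1\pm K^{-1/5})D^2\phi(v_0)$. Use $M=M_-$ for (a) and $M=M_+$ for (b). Give $x\in\R^d$ the coordinates
\[
h=x_1+\dots+x_d,\qquad y=M^{1/2}\bigl((x_1,\dots,x_n)-hv_0\bigr).
\]
For small $a$, regularity gives $M_-\le-D^2\phi\le M_+$ on the part of $\Delta$ where $|y|\le2r$. Extend $\phi$ homogeneously, and let $P$ be its tangent linear function at $v_0$. Integrate twice along rays from $v_0$, using concavity beyond $|y|=r$. For $x$ in the orthant this gives, in cases (a) and (b) respectively,
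\begin{equation}\label{quad}
\phi(x)\le P(x)-h\Lambda_r(y/h),\qquad\qquad \phi(x)\ge P(x)-\frac{|y|^2}{2h}\quad\text{if }|y|\le2rh.
\end{equation}

In the coordinates $(y,h)$ the marks have intensity $\tilde\nu=(\det M)^{-1/2}\nu$. By \eqref{G},
\[
G(\tilde\nu)=(1+O(K^{-1/5}))\gamma=\gamma+O(K^{Ca-6/5}).
\]
Proposition \ref{pr:prune} applies to $\tilde\nu$ with $J=\lceil K^{3a}\rceil$, $b^d=K^{Ca-(d+1)/2}$ and $V=K^{C'a-1/2}$. For small $a$ its error satisfies $\e\le K^{-1-1/(9d)}$.

Let $T$ and $T'$ be the passage times before and after adding the marks. Let $z_N$ be a lattice point of height $N$ at bounded distance from the ray through $v_0$. We keep $K$ fixed and let $N\to\infty$. The random inequalities below hold with probability tending to $1$.

(a) Take an optimal path for $T'(0,z_N)$. Let $z^1,\dots,z^m$ be its sites whose cells contain a mark, and put $z^0=0$, $z^{m+1}=z_N$. By \eqref{BSV1} for Bernoulli weights, $m\le C\nu(2^K,\infty)^{1/d}N\le2^{-K}N$. Let $\pi_0$ be the polygon through the $z^i$, in the coordinates $(y,h)$. Lemma \ref{lem:bdd}(a) and \eqref{quad} give
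\[
\sum_iT(z^i,z^{i+1})\le P(z_N)-\int\Lambda_r(\pi_0')+K^{-2}N.
\]
Choose the heaviest mark in each of the $m$ cells. Discard those with height outside $(0,N)$; there are at most $d$. Ordered by height, the rest form a chain $\pi$. Each vertex of $\pi$ is within $CK^a$ of the point of $\pi_0$ at the same height. Since $\Lambda_r$ is convex and $1$-Lipschitz,
\[
\int\Lambda_r(\pi')\le\int\Lambda_r(\pi_0')+CK^a(m+1).
\]
It follows that
\[
T'(0,z_N)\le P(z_N)+W(\pi)-\int\Lambda_r(\pi')+2K^{-2}N+o(N).
\]
Now use Proposition \ref{pr:prune}(a) and divide by $N$.

(b) Take the chain $\pi$ of Proposition \ref{pr:prune}(b), chosen as a function of the marks alone. It has $m+1\le N/(V2^K)\le K2^{-K}N$ segments. Let $z^1,\dots,z^m$ be the sites whose cells contain its marks, with $z^0=0$ and $z^{m+1}=z_N$.

The height increments of $\pi$ are exponentially large in $K$, so each increment $z^{i+1}-z^i$ satisfies $|y|\le2rh$. In particular it lies in the open orthant. Rounding to the lattice changes the cost of a segment by at most $CK^a$. Also
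\[
T'(0,z_N)\ge\sum_iT(z^i,z^{i+1})+W(\pi)-Lm.
\]
Average over $Y$, which is independent of $\pi$. By Lemma \ref{lem:bdd}(b) and \eqref{quad}, the result is at least
\[
P(z_N)+W(\pi)-\frac12\int|\pi'|^2-K^{-2}N-CK^9L(m+1).
\]
The last term is at most $CK^{10}2^{-K^a/2}N\le K^{-2}N$. Since $T'\ge0$ on the exceptional event, we may take expectations and divide by $N$.
\end{proof}

We now represent $F$ by marks and cut its tail into blocks. Define $\nu$ on $(2^k,\infty)$ by $\nu(s,\infty)=-\log F[0,s]$ for $s\ge2^k$. Adding marks with intensity $\nu$ to weights with distribution $F_k$ produces weights $X$ with distribution exactly $F$. For large $k$ we have $\sigma_j(F)\le\sigma_j(\nu)\le2\sigma_j(F)$ for all $j\ge k$.

Divide the octaves $j\ge k$ into consecutive groups $\mathcal I_1,\mathcal I_2,\dots$, where a group that starts at $j$ has $\lceil j^a\rceil$ members. Put $m=\lceil k^a\rceil+1$. For $q\in\{1,\dots,m\}$, define weights $X^{(q)}$ by discarding the marks in all groups $\mathcal I_i$ with $i\le q$ or $i\equiv q\pmod m$. Let $\Psi^{(q)}$ be their time constant.

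Fix $q$ for now. The surviving octaves form blocks of $m-1$ groups each. Let the $i$th block start at octave $K_i$, and let $\nu_i$ be the restriction of $\nu$ to it. Let $g_0=\Psi_{F_k}$, and let $g_i$ be the time constant after the first $i$ blocks have been added. Then $g_i\uparrow\Psi^{(q)}$ and $\|g_i\|\le A$. Each block is preceded by a discarded group, so for large $k$ Lemma \ref{lem:step} applies to the step from $g_{i-1}$ to $g_i$, with $K=K_i$. Put
\[
t_i=G(\nu_1)+\dots+G(\nu_i),\qquad\tau_q=\lim_it_i.
\]
By \eqref{G} and \eqref{BSV1}, $\tau_q\le CR_k(F)\le CA^2$ and $G(\nu_i)\le K_i^{4a-1}$.

\begin{lem}\label{lem:comp}
Let $D\subset\Delta$, and let $\phi(t,v)$ be concave in $v\in\Delta$ for $0\le t\le\tau_q$. Suppose that at every point of $[0,\tau_q]\times D$ it is $k$-regular, solves \eqref{flow}, and satisfies $|\phi_{tt}|\le k^a$. Suppose also that $g_0\le\phi(0,\cdot)$ on $\Delta$, and that $g_i\le\phi(t_i,\cdot)$ on $\Delta\setminus D$ for all $i$. Then
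\[
g_i\le\phi(t_i,\cdot)+Ck^{-1/(10d)}\quad\text{on }\Delta\text{ for all }i.
\]
If $B(v,k^{-a})\subset\Delta$ for all $v\in D$, the same holds with the three comparisons reversed and the error subtracted.
\end{lem}

\begin{proof}
Let $e_i=2\sum_{l\le i}K_l^{-1-1/(10d)}$, which is at most $Ck^{-1/(10d)}$. Assume that $g_{i-1}\le\phi(t_{i-1},\cdot)+e_{i-1}$. Lemma \ref{lem:step}(a) gives, on $D$,
\[
g_i\le\phi(t_{i-1},\cdot)+G(\nu_i)\phi_t(t_{i-1},\cdot)+e_{i-1}+K_i^{-1-1/(10d)}\le\phi(t_i,\cdot)+e_i ,
\]
because the Taylor remainder in time is at most $K_i^{9a-2}$. Off $D$ the bound holds by hypothesis. The reverse statement uses Lemma \ref{lem:step}(b) in the same way.
\end{proof}

\begin{lem}\label{lem:gap}
For some $c=c(d)>0$ and all $k\ge k_0(d,A)$, we have $\|\Psi^{(q)}-S_{\tau_q}g_0\|\le k^{-c}$.
\end{lem}

\begin{proof}
Here constants $C$ may depend on $A$. Put $\delta=k^{-a'}$. Take $a'=a'(d)<a$ so small that Proposition \ref{pr:smooth}, used with $\delta/2$, supplies the regularity required in Lemma \ref{lem:comp}. By \eqref{basic}, for $t\le\tau_q$,
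\begin{equation}\label{edge}
\|S_{t+\delta}g_0-S_tg_0\|\le C\delta^{1/d},\qquad S_{t+\delta}g_0\le g_0+C\delta^{1/d}\quad\text{off }\Delta_\delta.
\end{equation}
Since $g_i\ge g_0$, the reverse form of Lemma \ref{lem:comp} applies with $D=\Delta_\delta$ and $\phi=S_{t+\delta}g_0-C\delta^{1/d}$. It gives $g_i\ge S_{t_i}g_0-C\delta^{1/d}$.

For the upper bound we first control $g_i$ near the boundary. Let $p$ be a supergradient of $g_0$ at a point $x^0\in\Delta$, and put
\[
\phi(t,x)=p\cdot x+(S_{\kappa t+\delta}0)(x+\delta\one),\qquad\kappa=(1+d\delta)^{-2/(d+1)}.
\]
By scaling, $\phi$ solves \eqref{flow}. It is $k$-regular at every point of $\Delta$, because $(x+\delta\one)/(1+d\delta)\in\Delta_{\delta/2}$. Apply Lemma \ref{lem:comp} with $D=\Delta$ and evaluate at $x^0$. If $x^0\notin\Delta_\delta$, this gives $g_i(x^0)\le g_0(x^0)+C\delta^{1/d}$.

We can now apply Lemma \ref{lem:comp} with $D=\Delta_\delta$ and $\phi=S_{t+\delta}g_0+C\delta^{1/d}$. With \eqref{edge} it gives $g_i\le S_{t_i}g_0+C\delta^{1/d}$. Let $i\to\infty$.
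\end{proof}

It remains to fill the gaps. Let $X^*(z)$ be the largest weight of a mark in the cell of $z$ that belongs to $\mathcal I_1\cup\dots\cup\mathcal I_m$, or $0$ if there is none. These groups contain at most $k^{3a}$ octaves. So by \eqref{BSV1} the time constant of $X^*$ is at most $k^{-1/4}$ on $\Delta$. A mark in any later group is discarded for exactly one value of $q$. Hence
\[
X^{(q)}\le X\le X^*+\frac1{m-1}\sum_{q'=1}^mX^{(q')}.
\]
By sublinearity, on $\Delta$,
\[
\max_q\Psi^{(q)}\le\Psi_F\le\max_q\Psi^{(q)}+Ak^{-a}+k^{-1/4}.
\]
Put $\tau=\max_q\tau_q$. Since $S_tg_0$ increases with $t$, we have $\max_qS_{\tau_q}g_0=S_\tau g_0$. Lemma \ref{lem:gap} now gives the first assertion of the theorem, with a smaller $c$.

We have already seen that $\tau\le CR_k(F)$. Averaging \eqref{G} over $q$ gives $\tau\ge C^{-1}(R_k(F)-Ak^{3a-1})$. This proves Theorem \ref{thm:flow}.\qed

\subsection{Invariance of the set of limit shapes}

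The theorem also says something about bounded weights.

\begin{cor}
The closure in $\|\cdot\|$ of the set of time constants of bounded nonnegative i.i.d.\ weights is mapped into itself by $S_t$, for every $t\ge0$.
\end{cor}

\begin{proof}
By \eqref{basic} it is enough to approximate $S_tg$ when $g$ is the time constant of bounded weights. Add to these weights marks with intensity
\[
\lambda\sum_{k\le j<2k}2^{-jd}j^{-(d+1)/2}\,\delta_{2^{j+1}}.
\]
By \eqref{G}, the time $\tau$ constructed above is $\lambda^{2/(d+1)}$ times a number that stays bounded away from $0$ and $\infty$ as $k\to\infty$. Choose $\lambda=\lambda_k$ so that $\tau=t$. By \eqref{BSV1} the hypotheses of Theorem \ref{thm:flow} hold with $A$ independent of $k$. Let $k\to\infty$.
\end{proof}

\section{Analyticity of the limiting shape}\label{sec:reg}

We now apply Theorem \ref{thm:flow} at all scales of one fixed distribution.

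\begin{thm}\label{thm:reg}
Let $d\ge2$, and let $F$ be a distribution on $[0,\infty)$ with $\sum_j\sigma_j(F)<\infty$ and $\sigma_j(F)=O(1/j)$ as $j\to\infty$.

{\rm(a)} For every $m\ge2$ there is $\e=\e(d,m)>0$ with the following property. If $R_k(F)\ge k^{-\e}$ for all large $k$, then $\Psi_F$ is of class $C^m$ on $(0,\infty)^d$, and $D^2\Psi_F$ is negative definite throughout $\Delta$.

{\rm(b)} If $\liminf_{k\to\infty}R_k(F)\log k>0$, then $\Psi_F$ is real analytic on $(0,\infty)^d$, and $D^2\Psi_F$ is negative definite throughout $\Delta$.
\end{thm}

The first assumption says only that $\Psi_F$ is finite. The second follows from the first, by \eqref{Rtail}, whenever $s^d\Pb(X>s)$ is eventually nonincreasing. For the tails \eqref{example} with $\beta>\frac{d+1}2$, formula \eqref{Rtail} gives $R_k\asymp(\log k)^{1-2\beta/(d+1)}$. For tails of order $s^{-d}(\log s)^{-\beta}$ it gives $R_k\asymp k^{1-2\beta/(d+1)}$. This yields the examples listed in the introduction.

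\subsection{Proof of Theorem \ref{thm:reg}}

In this proof constants may depend on $F$ and on a fixed closed ball $B_0\subset\Delta$. The constants in exponents of $k_j$ depend only on $d$ and $m$.

Let $k_j$ be integers with $k_{j+1}\ge2k_j$ for large $j$. Apply Theorem \ref{thm:flow} to the distribution $F_{k_{j+1}}$ with $k=k_j$, and call the resulting time $t_j$. Put $\tau_j=\sum_{i\ge j}t_i$ and
\[
U_j(t,\cdot)=S_{\tau_j+t}\Psi_{F_{k_j}},\qquad-\tau_j\le t\le0.
\]
By the theorem and the contraction in \eqref{basic}, for large $j$,
\begin{equation}\label{seq}
C^{-1}R_{k_j}-Ck_j^{-c}\le\tau_j\le CR_{k_j},\qquad\sup_{-\tau_j\le t\le0}\|U_j(t,\cdot)-U_{j-1}(t,\cdot)\|\le k_{j-1}^{-c}.
\end{equation}
Since $\tau_j\to0$ and $\Psi_{F_{k_j}}\uparrow\Psi_F$, we have $U_j(0,\cdot)\to\Psi_F$.

For part (a), take $k_j=2^j$ and $\e<c$. Then $\tau_j\ge k_j^{-2\e}$ for large $j$. On $B_0$, Proposition \ref{pr:smooth} gives
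\[
\|U_j(0,\cdot)\|_{C^{m+1}}\le k_j^{C\e},\qquad-D^2U_j(0,\cdot)\ge k_j^{-C\e}I.
\]
Interpolation with \eqref{seq} gives $\|U_j(0,\cdot)-U_{j-1}(0,\cdot)\|_{C^m}\le Ck_j^{C\e-c/(m+1)}$. For small $\e$ these bounds are summable, and their sum beyond $j$ is of smaller order than the lower bound on $-D^2U_j$. This proves (a).

For part (b), put $h_j=2^{-j}$, $I_j=[-h_j,0]$ and $k_j=\lceil\exp(c_0/h_j)\rceil$. If $c_0$ is small, then $\tau_j\ge2h_j$ for large $j$. By Proposition \ref{pr:smooth}, each derivative of $U_j$ on $I_j\times B_0$ is bounded by a power of $1/h_j$. Interpolating with \eqref{seq}, we find $c_1>0$ such that for large $j$
\begin{equation}\label{tiny}
\|U_j-U_{j-1}\|_{C^{n+5}(I_j\times B_0)}\le e^{-5c_1/h_j}.
\end{equation}
In particular the $U_j$ are bounded in $C^{n+5}(I_j\times B_0)$, and $D^2U_j-D^2\Psi_F\to0$ uniformly on these sets. Let $v_0$ be the center of $B_0$, and put $M_*=D^2\Psi_F(v_0)$. This matrix is negative definite by (a).

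We show that the functions $U_j(0,\cdot)$ have a common radius of analyticity at $v_0$. We use the parameter trick of Angenent \cite{Ang}, in the localized form of \cite{EPS}: translate the solution by a parameter $\zeta$ and solve for its dependence on $\zeta$.

For a compact time interval $I$, let $\cA(I)$ be the Banach algebra of functions
\[
q(t,v)=\int_{\R^n}e^{i\xi\cdot v}\hat q(t,\xi)\,d\xi,\qquad\hat q\in L^1(\R^n;C(I)),
\]
with norm $|q|_\cA=\int\sup_t|\hat q(t,\xi)|\,d\xi$. For smooth $q$ supported in a spatial ball of radius $\rho$,
\begin{equation}\label{wiener}
|q|_\cA\le C\sum_{i\le n+1}\rho^i\sup|D^iq|.
\end{equation}
Let $\cB(I)$ be the Banach algebra of power series $\sum_\alpha q_\alpha(t,v)\zeta^\alpha$ in $\zeta\in[-1,1]^n$, with norm $|q|_\cB=\sum_\alpha|q_\alpha|_\cA$.

Let $\chi$ be a fixed smooth cutoff, rescaled so that it is supported in $B(v_0,\rho)$ and equals $1$ on $B(v_0,\rho/2)$. Let $\psi$ be smooth and supported in $B(v_0,\rho/4)$, with $\psi(v_0)=1$. For $\eta>0$ define
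\[
E_j=\chi\,(D^2U_j-M_*),\qquad E_j^\sharp(t,v,\zeta)=E_j(t,v+\eta\psi(v)\zeta).
\]

\begin{lem}\label{lem:induct}
There is $\kappa>0$, depending only on $M_*$, with the following property. For every small $\rho$ there are $\eta_0>0$ and $j_1$ such that, if $\eta\le\eta_0$, $j>j_1$ and $|E^\sharp_{j-1}|_{\cB(I_j)}\le\kappa$, then
\[
|E_j^\sharp-E_{j-1}^\sharp|_{\cB(I_{j+1})}\le e^{-c_1/h_j}.
\]
\end{lem}

\begin{proof}
Write $h=h_j$. Choose smooth functions $\chi_0,\theta:I_j\to[0,1]$ by rescaling fixed ones. The function $\chi_0$ vanishes near $-h$ and equals $1$ on $[-3h/4,0]$. The function $\theta$ vanishes on $[-h,-3h/4]$ and equals $1$ on $I_{j+1}$. Put $w=\chi_0\chi(U_j-U_{j-1})$, and define $e$ by
\[
w_t=f(M_*+E_{j-1}+D^2w)-f(M_*+E_{j-1})+e.
\]
Both $U_j$ and $U_{j-1}$ solve \eqref{flow}, so $e=0$ on $[-3h/4,0]\times B(v_0,\rho/2)$. By \eqref{tiny} and \eqref{wiener}, $|e|_\cA\le e^{-4c_1/h}$ for large $j$.

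Let $\Theta(t,v)=(t,v+\eta\theta(t)\psi(v)\zeta)$ and $w^\sharp=w\circ\Theta$. For small $\eta$, the map $\Theta$ moves points only within the region where $e=0$. Hence $e\circ\Theta=e$. The chain rule gives $(\partial_iw)\circ\Theta=\cD_iw^\sharp$, where
\[
\cD_i=\partial_i-\frac{\eta\theta\,\partial_i\psi}{1+\eta\theta\,\zeta\cdot\nabla\psi}\;\zeta\cdot\nabla .
\]
The coefficients of $\cD-\nabla$ and $\cD^2-D^2$ have $\cB$-norm at most $C_\psi\eta$, where $C_\psi$ depends on $\psi$. We obtain
\begin{equation}\label{deformed}
w^\sharp_t=f(M_*+\tilde E+\cD^2w^\sharp)-f(M_*+\tilde E)+\eta\theta'\psi\,\zeta\cdot\cD w^\sharp+e.
\end{equation}
Here $\tilde E(t,v,\zeta)=E^\sharp_{j-1}(t,v,\theta(t)\zeta)$, so $|\tilde E|_\cB\le\kappa$.

The operator $L_0=f'(M_*)\cdot D^2$ is elliptic with constant coefficients. Let $\cR q$ be the solution of $(\partial_t-L_0)\cR q=q$ that vanishes at time $-h$. Put $\mu=c_1/h^2$ and $|q|_\mu=|e^{-\mu(t+h)}q|_\cB$. Then
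\[
|q_1q_2|_\mu\le|q_1|_\cB|q_2|_\mu,\qquad|q|_\mu\le|q|_\cB\le e^{c_1/h}|q|_\mu .
\]
At frequency $\xi$, Duhamel's formula gains the factor $(\mu+c|\xi|^2)^{-1}$ in the weighted norm. Therefore
\begin{equation}\label{maxreg}
|D^2\cR q|_\mu+\sqrt\mu\,|\nabla\cR q|_\mu\le C_*|q|_\mu ,
\end{equation}
where $C_*$ denotes constants that depend only on $M_*$.

By \eqref{deformed}, for each fixed $\zeta$ the function $q=(\partial_t-L_0)w^\sharp$ is a fixed point of
\[
\Xi(q)=\mathcal N(\cD^2\cR q)+f'(M_*)\cdot(\cD^2-D^2)\cR q+\eta\theta'\psi\,\zeta\cdot\cD\cR q+e,
\]
where $\mathcal N(P)=f(M_*+\tilde E+P)-f(M_*+\tilde E)-f'(M_*)\cdot P$.

Consider $\Xi$ on the ball $|q|_\mu\le e^{-3c_1/h}$ of $\cB(I_j)$. There $|\cD^2\cR q|_\cB\le Ce^{-2c_1/h}\le\kappa$. Since $f$ is analytic at $M_*$, for small $\kappa$ we have
\[
|\mathcal N(P)-\mathcal N(P')|_\mu\le C_*\kappa|P-P'|_\mu\qquad\text{whenever }|P|_\cB,|P'|_\cB\le\kappa.
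\]
Also $|\theta'|/\sqrt\mu\le C/\sqrt{c_1}$. By \eqref{maxreg}, the Lipschitz constant of $\Xi$ is at most
\[
C_*\kappa+C_*C_\psi\,\eta\,(1+c_1^{-1/2}).
\]
Choose $\kappa$, and then $\eta_0$, to make this at most $\frac12$. Since $\Xi(0)=e$, the map $\Xi$ is a contraction of the ball into itself and has a fixed point there.

For each fixed $\zeta$ the same estimates hold in $\cA(I_j)$. By \eqref{tiny} and \eqref{wiener}, $(\partial_t-L_0)w^\sharp$ lies in the corresponding ball. By uniqueness, it is the value at $\zeta$ of the fixed point in $\cB(I_j)$. Consequently $(D^2w)\circ\Theta=\cD^2w^\sharp$ belongs to $\cB(I_j)$ and has norm at most $Ce^{-2c_1/h}$.

On $I_{j+1}$ we have $\theta=\chi_0=1$, and
\[
E_j^\sharp-E_{j-1}^\sharp=(D^2w)\circ\Theta+\bigl[\chi D^2(U_j-U_{j-1})-D^2w\bigr].
\]
Indeed, the bracket vanishes on $B(v_0,\rho/2)$ and so is unchanged by $\Theta$. Its norm is at most $e^{-4c_1/h}$ by \eqref{tiny}. The lemma follows.
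\end{proof}

We now start the induction. By \eqref{wiener}, $|E_j|_{\cA(I_j)}\le C\rho+o(1)$ as $j\to\infty$. Choose $\rho$, and then $j_0\ge j_1$, so that
\[
|E_{j_0}|_{\cA(I_{j_0})}\le\kappa/4,\qquad\sum_{j>j_0}e^{-c_1/h_j}\le\kappa/2.
\]
A smooth solution of a parabolic equation with analytic nonlinearity is analytic in the space variables, locally uniformly in time \cite{Fried}. Apply this to $U_{j_0}$. For small $\eta$, Taylor expansion gives
\[
E^\sharp_{j_0}=E_{j_0}+\sum_{\alpha\ne0}\frac{(\eta\psi)^{|\alpha|}\,\partial^\alpha D^2U_{j_0}}{\alpha!}\,\zeta^\alpha .
\]
By \eqref{wiener}, the $\cB$-norm of the sum tends to $0$ with $\eta$. Fix $\eta\le\eta_0$ so that $|E_{j_0}^\sharp|_\cB\le\kappa/2$.

Lemma \ref{lem:induct} now applies for every $j>j_0$, by induction. Evaluate at $t=0$ and $v=v_0$. The functions $\zeta\mapsto D^2U_j(0,v_0+\eta\zeta)$ are power series whose coefficients converge in $\ell^1$. Their limit $D^2\Psi_F(v_0+\eta\zeta)$ is therefore an absolutely convergent power series on $[-1,1]^n$. Since $v_0\in\Delta$ was arbitrary and $\Psi_F$ is homogeneous, Theorem \ref{thm:reg} is proved.\qed

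\subsection{Density of analytic shapes}

\begin{cor}
Let $F$ be any distribution on $[0,\infty)$ with $\Psi_F<\infty$. There are distributions $F^{(k)}\to F$ in total variation whose time constants are real analytic, have negative definite Hessian on $\Delta$, and converge to $\Psi_F$ locally uniformly on $(0,\infty)^d$.
\end{cor}

\begin{proof}
Let $Y$ have distribution $F_k$. Let $Z\ge0$ be independent of $Y$, with tail \eqref{example} for $\beta=d+1$. Put $Z_k=Z$ if $Z>2^k$ and $Z_k=0$ otherwise, and let $F^{(k)}$ be the distribution of $\max\{Y,Z_k\}$. Then $F^{(k)}\to F$ in total variation, and Theorem \ref{thm:reg}(b) applies to each $F^{(k)}$.

The difference $\Psi_{F^{(k)}}-\Psi_{F_k}$ is nonnegative and at most the time constant of $Z_k$, which tends to $0$ by \eqref{BSV1}. Also $\Psi_{F_k}\uparrow\Psi_F$. Pointwise convergence of concave functions is locally uniform.
\end{proof}

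\end{document}
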